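\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\fab}{\mathrm{fab}}
\newcommand{\bt}{b_1^{(2)}}

\begin{document}
\title{Large groups and their finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group is large as soon as some open subgroup of its profinite completion maps onto a non-abelian free pro-$p$ group. Hence largeness is a profinite invariant of finitely generated groups, and likewise $p$-largeness is a pro-$p$ invariant. This removes the hypothesis of finite presentability from theorems published by Lackenaby in 2010. We also obtain criteria for largeness in terms of $L^2$-Betti numbers, homology growth and the first two homology groups.
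\end{abstract}

\section{Introduction}

A group is \emph{large} if one of its subgroups of finite index maps onto a non-abelian free group. For a prime $p$, it is \emph{$p$-large} if this subgroup can be chosen normal and of index a power of $p$. Since Baumslag and Pride \cite{BP78} proved that groups with two more generators than relators are large, many criteria for this property have been found. They are valuable because a finitely generated large group is SQ-universal, has infinite virtual first Betti number, and has the fastest possible type of subgroup growth.

A separate line of research asks which properties of a finitely generated group $\Gamma$ can be read from its finite quotients, or equivalently from its profinite completion $\widehat\Gamma$. Such properties are called \emph{profinite invariants}. They are scarce: for instance, neither finite presentability \cite{Lu14} nor amenability \cite{KS23} is one.

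The two subjects meet in the work of Lackenaby. He proved that if two \emph{finitely presented} groups have isomorphic profinite completions and one is large, then so is the other, and he proved the analogous statement for $p$-largeness and the pro-$p$ completion $\widehat\Gamma_p$ \cite[Theorems 1.1 and 1.2]{La10}. His method detects largeness through the growth of mod $p$ homology, and it needs a finite presentation. Indeed, criteria of this type are false for finitely generated groups \cite[Section 7]{La09}, and there are finitely generated torsion groups whose mod $p$ homology grows linearly \cite{SP12}. To our knowledge, it has remained open whether largeness is a profinite invariant in the class of all finitely generated groups. Our main result says that it is.

\medskip
\noindent\textbf{Theorem \ref{main}.} {\it Let $\Gamma$ be a finitely generated group and $p$ a prime. Then $\Gamma$ is large if and only if an open subgroup of $\widehat\Gamma$ maps onto a non-abelian free pro-$p$ group, and it is $p$-large if and only if an open subgroup of $\widehat\Gamma_p$ does.}
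\medskip

The proof goes through residually finite rationally solvable (RFRS) groups, whose definition is recalled in Section \ref{background}. In Section \ref{generating} we establish the following criterion.

\medskip
\noindent\textbf{Theorem \ref{rfrs}.} {\it A finitely generated RFRS group with positive first $L^2$-Betti number is large.}
\medskip

For finitely presented groups this is closely related to \cite[Theorem 1.6]{La10}, which assumes instead that the group is virtually residually $p$. That statement fails for finitely generated groups (Example \ref{torsion}).

The classical way to produce a free quotient is to place two distant walls in a long cyclic cover, so that no relator meets both. With infinitely many relators there may be no safe distance. The new step is Proposition \ref{width}: after passing to a subgroup of finite index and choosing the cyclic cover suitably, the rational relation module of \emph{any} finitely generated RFRS group is generated by relations of bounded width. We deduce it from Kielak's theorem on Novikov homology \cite{Ki20}.

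Section \ref{large} contains the proof of the main theorem, a criterion in terms of rational homology growth, and examples that delimit the hypotheses. In Section \ref{deficiency} we prove a version of the Baumslag--Pride theorem that makes no reference to a presentation: a finitely generated group with $\dim H_1-\dim H_2\geq 2$ over $\Q$ or over $\F_p$ is large.

Throughout, modules are left modules and homomorphisms between profinite groups are continuous. We write $b_1(G)=\dim H_1(G;\Q)$, and $G^{\fab}$ denotes the abelianization of $G$ modulo torsion.

\section{Background}
\label{background}

\subsection{Largeness and free pro-$p$ groups}

A group is large if it has a large quotient or a large subgroup of finite index. Similarly, it is $p$-large if it has a $p$-large quotient or a $p$-large normal subgroup of $p$-power index. For the last assertion, note that the normal core of a subnormal subgroup of $p$-power index again has $p$-power index. We use these facts without further comment.

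We refer to \cite{RZ10} for profinite groups. Recall that closed subgroups of free pro-$p$ groups are free pro-$p$, and that an open subgroup of index $d$ in the free pro-$p$ group of rank two has rank $d+1$.

\subsection{RFRS groups and $L^2$-Betti numbers}

The following notion is due to Agol.

\begin{definition}
A \emph{witnessing chain} for a group $G$ is a chain $G=G_0\geq G_1\geq\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to G_i^{\fab}$ for every $i$. A group is \emph{RFRS} if it has a witnessing chain.
\end{definition}

RFRS groups and residually torsion-free nilpotent groups are locally indicable. For a countable locally indicable group $G$, the division closure of $\Q G$ in the algebra of operators affiliated to $G$ is a division ring \cite[Theorem 1.1]{JL20}. It is the \emph{Linnell division ring} $\D(G)$. We need the following standard properties; see \cite[Section 3]{OS24} for the first two and \cite[Chapter 10]{Lu02} for the third.

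\begin{enumerate}
\item[(D1)] If $H\leq G$, then $\D(H)\subseteq \D(G)$, and multiplication $\D(H)\otimes_{\Q H}\Q G\to\D(G)$ is injective. It is bijective if $H$ is normal of finite index.
\item[(D2)] Let $\varphi:G\to\Z$ be onto, with kernel $H$, and let $\varphi(t)=1$. The inclusion of $\Q G$ in the division ring of skew Laurent series $\D(H)((t))$ extends to $\D(G)$.
\item[(D3)] The von Neumann rank of a matrix over $\Q G$ is its rank over $\D(G)$, and the first $L^2$-Betti number is $\bt(G)=\dim_{\D(G)}H_1(G;\D(G))$.
\end{enumerate}

Suppose that $G$ is non-trivial and generated by $n$ elements, and let $X$ be its Cayley graph. Then $C_1(X;\Q)=(\Q G)^n$, and the submodule of cycles $H_1(X;\Q)$ is the rational relation module. By (D3),
\begin{equation}
\label{rank}
\bt(G)=n-1-s,
\end{equation}
where $s$ is the dimension of the subspace of $\D(G)^n$ spanned by $H_1(X;\Q)$.

One half of L\"uck's approximation theorem holds without finite presentability.

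\begin{theorem}[{\cite[Theorem 1.1]{LO11}}]
\label{LO}
Let $G$ be an infinite finitely generated group, and $(G_i)$ a descending chain of normal subgroups of finite index with trivial intersection. Then
\[
\bt(G)\geq\limsup_{i}\frac{b_1(G_i)}{[G:G_i]}.
\]
\end{theorem}

\subsection{Novikov rings}

Given an epimorphism $\varphi:U\to\Z$, the \emph{Novikov ring} $\Lambda_\varphi$ consists of the formal sums $\sum_{g\in U}q_g g$, with $q_g\in\Q$, such that for every $j$ only finitely many $g$ with $\varphi(g)\leq j$ have $q_g\neq 0$. If $H=\ker\varphi$ and $\varphi(t)=1$, then $\Lambda_\varphi=\Q H((t))$. In particular, the augmentation of $\Q H$ induces a ring homomorphism $\Lambda_\varphi\to\Q((t))$.

\begin{theorem}[{Kielak \cite[Theorem 5.2]{Ki20}}]
\label{kielak}
Let $G$ be a non-trivial finitely generated group with a witnessing chain $(G_i)$. Let $\beta$ be a homomorphism between finitely generated free $\Q G$-modules such that $\D(G)\otimes_{\Q G}\beta$ is an isomorphism. Then there are a term $U=G_i$ and an epimorphism $\varphi:U\to\Z$ such that $\Lambda_{\varphi}\otimes_{\Q U}\beta$ and $\Lambda_{-\varphi}\otimes_{\Q U}\beta$ are isomorphisms.
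\end{theorem}

\begin{remark}
This is the cited theorem for a complex with two terms. Kielak obtains a non-empty open set of real characters that is invariant under non-zero scalars, and such a set contains a pair $\pm\varphi$ as above. The subgroup produced in his proof is a term of the chosen witnessing chain; see also \cite[Section 5]{Fi25}. We need this last fact only for the statements about $p$-largeness.
\end{remark}

\section{Generating the relations}
\label{generating}

The goal of this section is to prove Theorem \ref{rfrs}. We begin with the condition that will replace finite presentability.

Let a group $U$ act freely on a connected oriented graph $X$ with finite quotient, and let $\varphi:U\to\Z$ be an epimorphism. Choose a representative of each orbit of edges, and define the \emph{height} of the edge $ge$, for $e$ a representative, to be $\varphi(g)$. The \emph{width} of a $1$-chain or of an edge path is the largest difference between the heights of two of its edges. It is invariant under $U$.

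\begin{definition}
The pair $(X,\varphi)$ is \emph{narrow} if there is an $r$ such that $H_1(X;\Q)$ is spanned over $\Q$ by cycles of width at most $r$.
\end{definition}

A cycle is a linear combination of closed paths contained in its support, so we may equally ask for closed paths of width at most $r$. If $U$ is finitely presented, then every $\varphi$ gives a narrow pair. Bounded width of the relations is also the idea behind the splitting theorem of Bieri and Strebel \cite{BS78}.

For $H=\ker\varphi$ we regard $H_1(H;\Q)$ as a module over $\Q[U/H]=\Q[t^{\pm1}]$. The covering $X\to H\backslash X$ gives an exact sequence
\begin{equation}
\label{exact}
H_1(X;\Q)\longrightarrow H_1(H\backslash X;\Q)\longrightarrow H_1(H;\Q)\longrightarrow 0.
\end{equation}

\begin{proposition}
\label{width}
Let $G$ be a non-trivial finitely generated group with a witnessing chain $(G_i)$, and let $X$ be its Cayley graph for a finite generating set. There are a term $U=G_i$ and an epimorphism $\varphi:U\to\Z$, with kernel $H$, such that:
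\begin{enumerate}
\item the pair $(X,\varphi)$ is narrow;
\item the $\Q[t^{\pm1}]$-module $H_1(H;\Q)$ has rank at least $[G:U]\,\bt(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $C=C_1(X;\Q)=(\Q G)^n$ and $Z=H_1(X;\Q)\subseteq C$. Let $W$ be the subspace of $\D(G)^n$ spanned by $Z$, and choose a basis $z_1,\dots,z_s$ of $W$ consisting of elements of $Z$. These elements generate a free $\Q G$-submodule $E$ of $Z$, and $W=\D(G)\otimes_{\Q G}E$.

Choose $s$ of the $n$ coordinates so that the corresponding projection $\pr$ maps $W$ isomorphically onto $\D(G)^s$. Let $C'=(\Q G)^s$ be the summand of $C$ given by these coordinates. It is spanned by a $G$-invariant set of edges. The map
\[
\beta=\pr|_E:E\longrightarrow C'
\]
becomes an isomorphism over $\D(G)$. Take $U$ and $\varphi$ from Theorem \ref{kielak}, and put $d=[G:U]$.

As $\Q U$-modules, $C$, $C'$ and $E$ are free of ranks $nd$, $sd$ and $sd$. By (D1), the functors $\D(G)\otimes_{\Q G}-$ and $\D(U)\otimes_{\Q U}-$ agree on $\Q G$-modules. Thus
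\begin{equation}
\label{inject}
Z\subseteq W=\D(U)\otimes_{\Q U}E,\qquad \pr\text{ is injective on }W.
\end{equation}
For an interval $I$, let $C_I$ and $C'_I$ denote the chains of $C$ and $C'$ supported on edges with height in $I$. When $I$ is bounded, these are finitely generated free $\Q H$-modules.

\smallskip
\emph{Step 1: there is an $a\geq1$ such that $C'=\beta(E)+C'_{[0,a]}$.} This is the usual argument for finite domination (compare \cite{Ra95}). Let $e$ be one of the finitely many representative edges lying in $C'$. There is a $u\in\Lambda_\varphi\otimes_{\Q U}E$ with $\beta(u)=e$. Truncating the coordinates of $u$ at a sufficiently large value of $\varphi$, we write $u=u_0+u_1$, where $u_0\in E$ and $\beta(u_1)$ is supported in positive heights. The chain $\beta(u_1)=e-\beta(u_0)$ is finite. Hence $e\in\beta(E)+C'_{[1,a]}$ for large $a$. Using $\Lambda_{-\varphi}$, we get in the same way $e\in\beta(E)+C'_{[-a,-1]}$. Fix an $a$ that works for all the representatives.

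Translating by $U$, we see that every edge of $C'$ of height $j$ is congruent modulo $\beta(E)$ to an element of $C'_{[j+1,j+a]}$, and also to an element of $C'_{[j-a,j-1]}$. If $j<0$, the first lies in $C'_{[j+1,a]}$. If $j>a$, the second lies in $C'_{[0,j-1]}$. The claim follows by induction on the distance from $j$ to $[0,a]$.

\smallskip
Now put
\[
Z_0=\{z\in Z:\ \pr(z)\in C'_{[0,a]}\}.
\]
Since $E\subseteq Z$, Step 1 gives $Z=E+Z_0$. The definition of $Z_0$ restricts only the heights of the edges that lie in $C'$, but the next step shows that this controls all the others.

\smallskip
\emph{Step 2: there is a $c$ such that $Z_0\subseteq C_{[-c,c]}$.} By (D1), we have an inclusion
\[
\bigoplus_{j\in\Z}\D(H)\otimes_{\Q H}C_{[j,j]}=\D(H)\otimes_{\Q H}C\ \subseteq\ \D(U)\otimes_{\Q U}C.
\]
Let $W_0$ be the $\D(H)$-subspace of the left-hand side spanned by $Z_0$. It is contained in $W$. By (\ref{inject}), $\pr$ embeds it in $\D(H)\otimes_{\Q H}C'_{[0,a]}$, which has finite dimension over $\D(H)$. Therefore $W_0$ is spanned by finitely many elements of $Z_0$. These lie in $C_{[-c,c]}$ for some $c$. Then every element of $W_0$ has zero component in each height outside $[-c,c]$, and in particular $Z_0\subseteq C_{[-c,c]}$.

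\smallskip
The space $E$ is spanned over $\Q$ by the $G$-translates of $z_1,\dots,z_s$. They form finitely many $U$-orbits, so their widths are bounded. Together with Step 2 and the equality $Z=E+Z_0$, this proves statement 1.

\smallskip
\emph{Step 3: proof of statement 2.} Let $z\in Z$, and take $\xi\in\Lambda_\varphi\otimes_{\Q U}E$ with $\beta(\xi)=\pr(z)$. By (D2), the division ring $\mathcal L=\D(H)((t))$ contains both $\Lambda_\varphi$ and $\D(U)$. By (\ref{inject}), $z$ and $\xi$ both belong to $\mathcal L\otimes_{\Q U}E$. They have the same image under the isomorphism $\mathcal L\otimes\beta$, so they are equal. Hence, in $\Lambda_\varphi\otimes_{\Q U}C$, every $z\in Z$ is a $\Lambda_\varphi$-linear combination of the $sd$ elements of a $\Q U$-basis of $E$.

Apply the homomorphism $\Lambda_\varphi\to\Q((t))$. It follows that the image of $Z$ in $C_1(H\backslash X;\Q)=\Q[t^{\pm1}]^{nd}$ has rank at most $sd$. As $C_0(H\backslash X;\Q)$ has rank $d$, the module $H_1(H\backslash X;\Q)$ has rank at least $(n-1)d$. By (\ref{exact}) and (\ref{rank}), the rank of $H_1(H;\Q)$ is at least $(n-1-s)d=d\,\bt(G)$.
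\end{proof}

We next turn these two properties into a free quotient. For finitely presented groups, the following criterion goes back to Howie \cite{Ho98}; see also Button \cite{Bu08}. The use of two distant walls comes from \cite{BP78}. What has to be checked is that narrowness, which concerns only rational homology, is enough.

\begin{proposition}
\label{walls}
Let $U$ act freely on a connected oriented graph $X$ with finite quotient, and let $\varphi:U\to\Z$ be an epimorphism with kernel $H$. Suppose that $(X,\varphi)$ is narrow and that $H_1(H;\Q)$ has positive rank over $\Q[t^{\pm1}]$. Then $U_m=\varphi^{-1}(m\Z)$ maps onto a non-abelian free group for every sufficiently large $m$.
\end{proposition}

\begin{proof}
Fix $t\in U$ with $\varphi(t)=1$. Let $Y=H\backslash X$, and let $M$ be the quotient of $C_1(Y;\Q)$ by the image of $H_1(X;\Q)$. It is a finitely generated module over the principal ideal domain $\Q[t^{\pm1}]$, and by (\ref{exact}) it contains $H_1(H;\Q)$. Hence there are a module homomorphism $f:M\to\Q[t^{\pm1}]$ and a closed path $\gamma$ in $Y$ with $f(\gamma)\neq0$. Multiplying $f$ by a power of $t$, we may assume that $f(\gamma)$ has non-zero constant term.

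Let $\alpha(e)$ be the constant term of $f(e)$. Since $Y$ has finitely many $\langle t\rangle$-orbits of edges, the cochain $\alpha$ has finite support, and after rescaling it takes integer values. Moreover, $k=\alpha(\gamma)\neq0$. We also regard $\alpha$ as an $H$-invariant cochain on $X$. As such, it vanishes on every cycle.

Choose $r$ so that $\gamma$ and the support of $\alpha$ have heights in $[-r,r]$, and so that $H_1(X;\Q)$ is spanned by closed paths of width at most $r$. For $j\in\Z$, put $\alpha_j(e)=\alpha(t^{-j}e)$. This cochain is $H$-invariant, vanishes on the cycles of $X$, and is supported in heights belonging to $B_j=[j-r,j+r]$.

Let $\ell=3r+1$ and $m\geq2\ell$. Any two of the intervals $B_j$ with $j\in m\Z\cup(\ell+m\Z)$ are at distance greater than $r$. Label the edges of $X$ by elements of the free group $F(x,y)$, as follows:
\[
\lambda(e)=
\begin{cases}
x^{\alpha_j(e)}&\text{if the height of $e$ is in $B_j$ with $j\in m\Z$,}\\
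y^{\alpha_j(e)}&\text{if the height of $e$ is in $B_j$ with $j\in \ell+m\Z$,}\\
1&\text{otherwise.}
\end{cases}
\]
The labelling is $U_m$-invariant, because $\alpha_{j+\varphi(g)}(ge)=\alpha_j(e)$ for all $g\in U$. Reading labels along paths therefore defines a homomorphism
\[
\rho:\pi_1(U_m\backslash X)\longrightarrow F(x,y).
\]

We claim that $\rho$ is trivial on $\pi_1X$. A closed path of $X$ of width at most $r$ meets at most one of the chosen intervals. Its label is then a power of a single letter, with exponent the value of some $\alpha_j$ on a cycle. So its label is trivial. If the free group $\rho(\pi_1X)$ were non-trivial, it would map onto $\Z$. This would give a non-zero linear form on $H_1(X;\Q)$ that vanishes on all closed paths of width at most $r$, which is impossible.

Thus $\rho$ factors through $\pi_1(U_m\backslash X)/\pi_1X\cong U_m$. The paths $\gamma$ and $t^\ell\gamma$ project to closed paths of $U_m\backslash X$ with labels $x^k$ and $y^k$. So the image of $\rho$ contains a conjugate of $x^k$ and a conjugate of $y^k$. It is a non-cyclic subgroup of $F(x,y)$, and hence a non-abelian free group.
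\end{proof}

\begin{theorem}
\label{rfrs}
A finitely generated RFRS group $G$ with $\bt(G)>0$ is large. If $G$ has a witnessing chain whose terms have $p$-power index, then it is $p$-large.
\end{theorem}

\begin{proof}
Proposition \ref{width} provides a term $U$ of the chain and an epimorphism $\varphi$ that satisfy the hypotheses of Proposition \ref{walls}. For the second assertion, take $m$ to be a large power of $p$.
\end{proof}

\section{Large groups}
\label{large}

\subsection{Completions and dense subgroups}

The link with completions is that subgroups of free pro-$p$ groups are RFRS. For parafree groups this observation appears in \cite[Theorem 9.2]{Re15}.

\begin{proposition}
\label{dense}
Every finitely generated dense subgroup $G$ of the free pro-$p$ group $\Phi$ of rank two is $p$-large.
\end{proposition}

\begin{proof}
Let $\Phi_0=\Phi$, let $\Phi_{i+1}$ be the Frattini subgroup of $\Phi_i$, and put $G_i=G\cap\Phi_i$. The groups $G_i$ are normal in $G$ and have trivial intersection. Each $G_i$ is dense in $\Phi_i$, and $d_i=[G:G_i]=[\Phi:\Phi_i]$ is a power of $p$.

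The abelianization of $\Phi_i$ as a pro-$p$ group is $\Z_p^{d_i+1}$. The image of $G_i$ in it is finitely generated, torsion-free and dense, so it is free abelian of rank at least $d_i+1$. This has two consequences. First, the kernel of $G_i\to G_i^{\fab}$ lies in the closed commutator subgroup of $\Phi_i$, and hence in $G_{i+1}$. So $(G_i)$ is a witnessing chain. Second, $b_1(G_i)\geq d_i+1$, so $\bt(G)\geq1$ by Theorem \ref{LO}. Now apply Theorem \ref{rfrs}.
\end{proof}

\begin{theorem}
\label{main}
Let $\Gamma$ be a finitely generated group and $p$ a prime.
\begin{enumerate}
\item $\Gamma$ is large if and only if an open subgroup of $\widehat\Gamma$ maps onto a non-abelian free pro-$p$ group.
\item $\Gamma$ is $p$-large if and only if an open subgroup of $\widehat\Gamma_p$ maps onto a non-abelian free pro-$p$ group.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P$ be $\widehat\Gamma$ or $\widehat\Gamma_p$, according to the case, and suppose that an open subgroup $V$ of $P$ maps onto a non-abelian free pro-$p$ group. The normal core of $V$ has the same property. So we may assume that $V$ is normal and maps onto the free pro-$p$ group $\Phi$ of rank two. The preimage $\Delta$ of $V$ in $\Gamma$ is a normal subgroup of index $[P:V]$. It is finitely generated, and its image in $\Phi$ is dense. By Proposition \ref{dense}, $\Delta$ is $p$-large. Hence $\Gamma$ is large, and it is $p$-large when $P=\widehat\Gamma_p$.

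Conversely, let $\Delta\leq\Gamma$ be a subgroup of finite index that maps onto a free group of rank two. Its closure in $\widehat\Gamma$ is an open subgroup isomorphic to $\widehat\Delta$, which maps onto $\Phi$. If $\Delta$ is normal of $p$-power index, then its closure in $\widehat\Gamma_p$ is open and isomorphic to $\widehat\Delta_p$, which also maps onto $\Phi$.
\end{proof}

\begin{corollary}
\label{invariant}
Let $\Gamma$ and $\Delta$ be finitely generated groups. If $\widehat\Gamma\cong\widehat\Delta$ and $\Delta$ is large, then $\Gamma$ is large. If $\widehat\Gamma_p\cong\widehat\Delta_p$ and $\Delta$ is $p$-large, then $\Gamma$ is $p$-large. \qed
\end{corollary}

For example, a finitely generated group with the same lower central quotients $\Gamma/\gamma_c\Gamma$ as a non-abelian free group is $p$-large for every $p$. For finitely presented groups, see \cite[Theorem 1.3]{La10}. We also obtain a strong form of the Tits alternative.

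\begin{corollary}
A finitely generated abstract subgroup of a free pro-$p$ group is abelian or $p$-large. A finitely generated abstract subgroup of a free profinite group is metabelian or large.
\end{corollary}

\begin{proof}
Let $P$ be the closure of the subgroup. In the first case $P$ is free pro-$p$, so it is abelian or maps onto $\Phi$, and Proposition \ref{dense} applies.

In the second case $P$ and its open subgroups are projective. Suppose that an open subgroup $V$ maps onto $(\Z/p)^2$ for some $p$. This is the Frattini quotient of $\Phi$, so the map lifts to an epimorphism $V\to\Phi$, and we conclude as in Theorem \ref{main}. Otherwise every Sylow subgroup of every finite quotient of $P$ is cyclic. Then these quotients are metacyclic, and $P$ is metabelian.
\end{proof}

\subsection{Comparing the criteria}

Although the mod $p$ criteria of \cite{La09,La10} require a finite presentation, there is a rational criterion that does not. For a finitely generated group $\Gamma$ and a prime $p$, define characteristic subgroups of $p$-power index by
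\[
\Gamma_0=\Gamma,\qquad \Gamma_{i+1}=\ker\bigl(\Gamma_i\to\Gamma_i^{\fab}\otimes\F_p\bigr).
\]

\begin{theorem}
\label{growth}
Let $\Gamma$ be finitely generated. If $\limsup_i b_1(\Gamma_i)/[\Gamma:\Gamma_i]>0$, then $\Gamma$ is $p$-large. In particular, if there is an $\varepsilon>0$ such that $b_1(U)\geq\varepsilon[\Gamma:U]$ for all subgroups $U$ of finite index, then $\Gamma$ is $p$-large for every $p$.
\end{theorem}

\begin{proof}
Let $K=\bigcap_i\Gamma_i$, $G=\Gamma/K$ and $G_i=\Gamma_i/K$. Any homomorphism from $\Gamma_j$ to a free abelian group $A$ sends $\Gamma_{j+1}$ into $pA$. By induction, the image of $\Gamma_{i+k}$ in $\Gamma_i^{\fab}$ lies in $p^k\Gamma_i^{\fab}$. Hence $K$ has trivial image, and $G_i^{\fab}=\Gamma_i^{\fab}$.

It follows that $(G_i)$ is a witnessing chain and that $b_1(G_i)=b_1(\Gamma_i)$. In particular, $G$ is infinite. By Theorem \ref{LO} we have $\bt(G)>0$, so $G$ is $p$-large by Theorem \ref{rfrs}.
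\end{proof}

The next examples show that the natural weakenings of our hypotheses do not suffice.

\begin{example}
Let $U=\Z\wr\Z$, and let $\varphi$ be the projection onto the top group. Then $H_1(\ker\varphi;\Q)=\Q[t^{\pm1}]$, and the subgroup $\varphi^{-1}(p^i\Z)$ has first Betti number $p^i+1$. But $U$ is metabelian. So narrowness cannot be omitted from Proposition \ref{walls}, and the series in Theorem \ref{growth} cannot be replaced by an arbitrary chain of normal subgroups of $p$-power index. Similar examples are discussed in \cite[Section 7]{La09}.
\end{example}

\begin{example}
\label{torsion}
There are finitely generated residually $p$ torsion groups with positive first $L^2$-Betti number \cite{LO11}. There are also such groups in which $\dim H_1(U;\F_p)$ grows linearly with the index, as $U$ ranges over the normal subgroups of finite index \cite{SP12}. A torsion group is never large. Thus ``RFRS'' cannot be replaced by ``residually $p$'' in Theorem \ref{rfrs}, and rational homology cannot be replaced by mod $p$ homology in Theorem \ref{growth}.
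\end{example}

\begin{example}
Finite generation is needed in Theorem \ref{main}. Regard the free pro-$p$ group $\Phi$ of rank two as an abstract group. By a theorem of Serre, its subgroups of finite index are open, so $\widehat\Phi=\widehat\Phi_p=\Phi$. In an open subgroup every element has roots of all orders prime to $p$. Hence no such subgroup has a non-trivial free quotient.
\end{example}

\section{A homological Baumslag--Pride theorem}
\label{deficiency}

A group given by $n$ generators and $k$ relators satisfies $\dim H_1-\dim H_2\geq n-k$ over any field. We now show that, in the theorem of Baumslag and Pride, the left-hand side can take the place of the deficiency, even if the group has no finite presentation.

We use two facts about a finitely generated torsion-free nilpotent group $Q$. The ring $\Q Q$ is a Noetherian domain, and $\D(Q)$ is its Ore ring of fractions. The powers of its augmentation ideal $I$ have zero intersection \cite{Je55}.

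We also use approximation of ranks. Let $G$ be finitely generated and residually torsion-free nilpotent, and let $Q_c$ be its largest torsion-free nilpotent quotient of class at most $c$. By \cite[Theorem 1.5]{JL20} and (D3), every finite matrix $A$ over $\Q G$ satisfies
\begin{equation}
\label{approx}
\operatorname{rank}_{\D(G)}A=\lim_{c\to\infty}\operatorname{rank}_{\D(Q_c)}A.
\end{equation}

Finally, if $F$ is free of rank $n$ and $w\in F$, we write $\partial w\in(\Q F)^n$ for the row of Fox derivatives of $w$. For a quotient $G$ of $F$, the relation module in (\ref{rank}) is spanned by the images of the rows $\partial w$ with $w$ trivial in $G$.

\begin{proposition}
\label{nilpotent}
A finitely generated residually torsion-free nilpotent group $G$ with $\bt(G)>0$ is $p$-large for every $p$.
\end{proposition}

\begin{proof}
We first recall why $b_1(G)\geq\bt(G)+1$, an inequality due to Osin and Thom \cite{OT13}. Take $n$ generators of $G$, and $k=n-b_1(G)$ relations $w_1,\dots,w_k$ whose vectors of exponent sums are linearly independent. Suppose that the rows $\partial w_j$ were dependent over some $\D(Q_c)$. Clearing denominators, we get a non-trivial relation with coefficients in $\Q Q_c$. Let $I^e$ be the smallest power of the augmentation ideal that contains all these coefficients. Reduction modulo $I^{e+1}$ contradicts the independence of the vectors of exponent sums. So, by (\ref{approx}), the rows are independent over $\D(G)$, and (\ref{rank}) gives the inequality.

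Applying it to a subgroup $U$ of finite index, we get $b_1(U)\geq\bt(U)=[G:U]\,\bt(G)$. The result follows from Theorem \ref{growth}.
\end{proof}

\begin{theorem}
Let $\Gamma$ be a finitely generated group, $p$ a prime, and $K=\Q$ or $K=\F_p$. If
\[
\dim_K H_1(\Gamma;K)\geq\dim_K H_2(\Gamma;K)+2,
\]
then $\Gamma$ is $p$-large.
\end{theorem}

\begin{proof}
We begin as in Stallings \cite{St65}. Write $\Gamma=F/N$, with $F$ free of finite rank $n$. By the exact sequence
\[
0\to H_2(\Gamma;K)\to (N/[F,N])\otimes K\to K^n\to H_1(\Gamma;K)\to0,
\]
the space $(N/[F,N])\otimes K$ is spanned by elements $r_1,\dots,r_k\in N$ with $k\leq n-2$. Let $\Pi$ be the quotient of $F$ by the normal closure of these elements, and let $L$ be the kernel of $\Pi\to\Gamma$. Then $(L/[\Pi,L])\otimes K=0$.

Suppose that $K=\F_p$. Descending along a central series with elementary abelian factors, we see that $L$ has trivial image in every finite $p$-quotient of $\Pi$. Thus $\widehat\Pi_p\cong\widehat\Gamma_p$. By \cite{BP78}, $\Pi$ has a normal subgroup of any sufficiently large index that maps onto a non-abelian free group. So $\Pi$ is $p$-large, and so is $\Gamma$ by Corollary \ref{invariant}.

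Suppose now that $K=\Q$. The same argument, with torsion-free central factors, shows that $L$ has trivial image in every torsion-free nilpotent quotient of $\Pi$. Hence the largest residually torsion-free nilpotent quotient $G$ of $\Pi$ is a quotient of $\Gamma$. It is non-trivial, and by Proposition \ref{nilpotent} it suffices to prove that $\bt(G)>0$.

Let $w\in F$ be trivial in $G$, and let $Q$ be a torsion-free nilpotent quotient of $G$. We claim that, over $\D(Q)$, the row $\partial w$ lies in the span of $\partial r_1,\dots,\partial r_k$. Otherwise there is a column $v\in\D(Q)^n$ with $(\partial r_j)v=0$ for all $j$ and $(\partial w)v\neq0$. Clearing denominators on the right, we may take $v\in(\Q Q)^n$. Choose $e$ with $(\partial w)v\notin I^e$. The Magnus homomorphism
\[
F\longrightarrow(\Q Q/I^e)\rtimes Q,\qquad u\longmapsto\bigl((\partial u)v,\ \bar u\bigr),
\]
kills every $r_j$ but does not kill $w$. Its target is torsion-free nilpotent, which contradicts the triviality of $w$ in $G$. This proves the claim.

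Thus any finite set of rows $\partial w$, with $w$ trivial in $G$, has rank at most $k$ over every $\D(Q_c)$. By (\ref{approx}), the same holds over $\D(G)$. Now (\ref{rank}) gives $\bt(G)\geq n-1-k\geq1$.
\end{proof}

\end{document}
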